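\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\pf}{\noindent\textbf{Proof }}
\newcommand{\fin}{$\diamondsuit$\medskip}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hH}{\widehat{H}}

\begin{document}

\begin{center}
\textbf{Rigidity of coarse embeddings and proper holomorphic maps\\ of Teichm\"uller spaces.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textsc{Abstract}: We prove that a coarse embedding of a Teichm\"uller space of complex dimension at least two into one of no greater dimension lies at bounded distance from an isometry. The same holds for maps that are only coarsely bounded-to-one. We deduce that every proper holomorphic map between two such spaces is a biholomorphism. We also show that a proper holomorphic map from such a space to any complex manifold of the same dimension is the quotient by a finite group of automorphisms, and is a biholomorphism in genus at least four.\medskip

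\noindent\textsc{Keywords}: Teichm\"uller space, curve complex, coarse embedding, proper holomorphic map.

\section*{\S0. Introduction.}

By a theorem of Royden [Ro], completed by Earle-Kra [EK], an isometry or biholomorphism between Teichm\"uller spaces of dimension at least two comes from a homeomorphism of surfaces, up to two classical coincidences. Ivanov [Iva] found a geometric proof by first computing the automorphisms of the curve complex (see also Korkmaz [K] and Luo [L]). Shackleton [Sha] then showed that, for curve complexes, invertibility need not be assumed: local injectivity suffices if the complexity of the target does not exceed that of the source. Our purpose is to remove the assumption of invertibility for Teichm\"uller space itself, both as a metric space and as a complex manifold.

Surfaces will be compact, connected and orientable, and of positive \textit{complexity} $\kappa(\Sigma)=3\,\mathrm{genus}(\Sigma)+|\partial\Sigma|-3$. We write $\C(\Sigma)$ for the curve complex and $\T(\Sigma)$ for the Teichm\"uller space of complete finite area hyperbolic structures on the interior of $\Sigma$. This is a complex manifold of dimension $\kappa(\Sigma)$, and we give it the Teichm\"uller metric.

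A map $F$ between metric spaces is \textit{$L$-regular} if $d(Fx,Fy)\le L\,d(x,y)+L$ for all $x,y$, and the preimage of each unit ball can be covered by $L$ unit balls. This notion is due to Benjamini-Schramm-Tim\'ar [BST]. Between Teichm\"uller spaces, quasi-isometric embeddings are regular. So are \textit{coarse embeddings}, for which the linear lower bound on distances is replaced by any function tending to infinity. A general regular map may identify points that are arbitrarily far apart. Our first main result is the following.

\begin{thm}
Let $\Sigma_1$ and $\Sigma_2$ be surfaces with $\kappa(\Sigma_1)\ge\max\{2,\kappa(\Sigma_2)\}$. Then, every $L$-regular map from $\T(\Sigma_1)$ to $\T(\Sigma_2)$ lies at bounded distance from a surjective isometry. The bound depends only on $L$ and the two surfaces.
\end{thm}

Both hypotheses are needed. In complexity one, Teichm\"uller space is the hyperbolic plane. When complexity increases, covering maps give isometric embeddings that are not coarsely onto.

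For quasi-isometries, Theorem 1 is the rigidity theorem of Eskin-Masur-Rafi [EMR] and Bowditch [Bow3]. We do not use that theorem, and as far as we know Theorem 1 is new already for quasi-isometric embeddings. The closest results for other spaces are those of Bowditch [Bow4] on quasi-isometric embeddings of mapping class groups, Rafi-Schleimer [RS] on quasi-isometries of curve complexes, and Gurieva [G] on measurable self-embeddings of mapping class groups. Obstructions to coarse embeddings coming from rank and from products of trees are studied by Bensaid [Ben] and Hagen-Sisto [HS].

One reason for working with regular maps is that proper holomorphic maps turn out to be regular. This leads to an extension of Royden's theorem, analogous to Alexander's theorem [A] for the unit ball.

\begin{thm}
Let $\Sigma_1$ and $\Sigma_2$ be surfaces with $\kappa(\Sigma_1)\ge\max\{2,\kappa(\Sigma_2)\}$. Then, every proper holomorphic map from $\T(\Sigma_1)$ to $\T(\Sigma_2)$ is a biholomorphism.
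\end{thm}

No equivariance and no boundary regularity is assumed. The estimate behind Theorem 2 remains available when the target is arbitrary. Combining it with Royden's theorem and the action on the curve complex, we obtain the analogue of Rudin's theorem [Ru] for the ball.

\begin{thm}
Let $\Sigma$ be a surface of complexity at least two, and let $F$ be a proper holomorphic map from $\T(\Sigma)$ to a connected complex manifold of the same dimension. Then, the fibres of $F$ are the orbits of a finite group of automorphisms of $\T(\Sigma)$. If $\Sigma$ has genus at least four, $F$ is a biholomorphism.
\end{thm}

The bound on genus is sharp. For the closed surface of genus three, a hyperelliptic involution fixes a hypersurface of $\T(\Sigma)$, and the quotient is a manifold.

Theorem 1 is proved in \S1, and Theorems 2 and 3 in \S2. The proof of Theorem 1 counts points in balls, and so does not apply to the Weil-Petersson metric. It would be interesting to know for which surfaces its coarse self-embeddings are rigid.

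\section*{\S1. Embeddings between Teichm\"uller spaces.}

We call the two-holed torus and the closed surface of genus two \textit{exceptional}. Their Teichm\"uller spaces and curve complexes are isomorphic to those of the five-holed and six-holed spheres respectively [EK], [L]. In proving the three theorems we may therefore assume that no surface is exceptional.

The argument runs as follows. The region where a pants decomposition is short is a product of horoballs, and so contains products of trees. A regular map cannot compress a product of randomly chosen subtrees. In an asymptotic cone such a product has top dimension, which forces its image to be a product too. Comparing these products around pentagons in the curve complex, we find that each horoball is sent along a single horoball. This gives a map of curve complexes, which determines our map on the thick part. Two further uses of the cone deal with the thin part.

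We begin with the combinatorial step. Let $\mathcal G$ be the curve graph of the five-holed sphere. It has no cycles of length three or four, and each of its edges lies in a pentagon [L]. In a surface of complexity $\kappa$, the link of a multicurve with $\kappa-2$ curves is either bipartite or isomorphic to $\mathcal G$. It is isomorphic to $\mathcal G$ if the multicurve is obtained from a pants decomposition by deleting two \textit{adjacent} curves, meaning two curves that border a common pair of pants.

We use Shackleton's theorem [Sha] in this form: for non-exceptional surfaces of the same complexity $\kappa\ge2$, a simplicial map of curve complexes that is injective on the star of each vertex is induced by a homeomorphism. Most cases of the next lemma are due to Hern\'andez Hern\'andez [He1], [He2] and Irmak [Irm].

\begin{lem}
Let $\Sigma_1$ and $\Sigma_2$ have the same complexity $\kappa\ge2$, and let $\phi:\C(\Sigma_1)\to\C(\Sigma_2)$ be a simplicial map that collapses no edge. Then, $\phi$ is an isomorphism. If neither surface is exceptional, $\phi$ is induced by a homeomorphism.
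\end{lem}

\pf We induct on $\kappa$, and may assume neither surface is exceptional. The case of the five-holed sphere is proved in [Irm]. For $\kappa\ge3$ it suffices to show that $\phi$ is injective on stars. Disjoint curves have distinct images, so we need only prove injectivity on the curves of each proper connected subsurface $Y$. Enlarging $Y$ if necessary, we assume $2\le\kappa(Y)<\kappa$.

Choose a multicurve $A$ whose complement consists of $Y$ and pairs of pants. The components of $\Sigma_2-\phi(A)$ have total complexity $\kappa(Y)$. If two of them had positive complexity, then some two adjacent curves of a pants decomposition of $Y$ would be sent into different components. Deleting these two curves, we would obtain a copy of $\mathcal G$ mapped to a bipartite graph, which the pentagon forbids. So $\phi$ maps $\C(Y)$ to the curve complex of a connected surface of complexity $\kappa(Y)$, and is injective there by induction. \fin

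We now collect the facts we need about $\T=\T(\Sigma)$. Constants in (A)--(D) depend only on $\Sigma$ unless stated otherwise.\medskip

\noindent(A) \textit{Bounded geometry.} There is $K$ such that every ball of radius $r$ can be covered by $K^{r+1}$ unit balls. Indeed, $\T$ is bilipschitz to a complete manifold of bounded geometry [McM].\medskip

\noindent(B) \textit{Projections} ([MM2], [Ra], [D]; see also [BHS]). A \textit{domain} is a connected essential subsurface of positive complexity, or an annulus around a curve. We identify an annulus, and also its boundary, with its core curve. A curve \textit{cuts} a domain if it cannot be isotoped off it. If two distinct domains are not disjoint, the boundary of one cuts the other.

Each domain $Y$ has a uniformly hyperbolic space, namely its curve graph or, for an annulus, a horoball recording twist and inverse length. There is a uniformly coarsely Lipschitz projection $\pi_Y$ from $\T$ to this space, and curves cutting $Y$ have projections too. We write $d_Y$ for the distance between projections. For every large $t$, the \textit{distance formula} says that $d(x,y)$ agrees with the sum of those $d_Y(x,y)$ exceeding $t$, up to multiplicative and additive constants depending on $t$. Behrstock's inequality and the bounded geodesic image theorem together give $K$ such that
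\begin{equation}
\partial Y\text{ cuts }Y'\ \text{ and }\ d_Y(x,y)\ge K\quad\Longrightarrow\quad d_{Y'}(x,\partial Y)\le d_{Y'}(x,y)+K.
\end{equation}

\noindent(C) \textit{Charts.} Let $H=\{\mathrm{Im}\,z\ge1\}\subset\mathbb H^2$, with base point $o=i$. By a \textit{marking} we mean a complete clean marking as in [MM2], that is, a base pants decomposition with transversal curves. Fix a small $\epsilon>0$. Given a marking $m$ with base $P$, and $z\in H^P$, let $x_m(z)\in\T$ have Fenchel-Nielsen lengths $\epsilon/\mathrm{Im}\,z_\alpha$ and twists $\mathrm{Re}\,z_\alpha$, counted in full turns from $m$.

By Minsky's product regions theorem [Min], the \textit{chart} $x_m$ is a uniform quasi-isometric embedding. For each $\alpha\in P$, letting the length of $\alpha$ vary freely extends it, up to bounded error, to a uniform quasi-isometric embedding of $\mathbb H^2\times H^{P-\alpha}$. Every point of $\T$ is uniformly close to a chart.

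Up to bounded error, $x_m(z)$ projects to $z_\alpha$ at $\alpha\in P$, and has the projections of $m$ in all other domains. So if $z$ equals $o$ outside the common base curves of $m$ and $m'$, then $d(x_m(z),x_{m'}(z))$ is bounded in terms of the distance from $m$ to $m'$ alone. We write $x_m(o)$ for $x_m(o,\dots,o)$, and call the set of these points the \textit{thick part}.\medskip

\noindent(D) \textit{Medians} ([Bow3]; see [Bow2], [Bow4] for median metric spaces). The space $\T$ has a coarse median of rank $\kappa=\kappa(\Sigma)$, and each $\pi_Y$ preserves medians up to uniformly bounded error. Every finite subset of $\T$ lies near the image of a finite median algebra under a map that preserves medians up to bounded error. These errors, and the size of the algebra, are bounded in terms of the size of the subset.

Fix a non-principal ultrafilter. All limits are taken along it, and statements about $n$ are meant for almost all $n$. Let $M$ be an asymptotic cone of $\T$, with any base points and any scales $r_n\to\infty$. After a bilipschitz change of metric, $M$ is a complete connected median metric space of rank at most $\kappa$. It is also bilipschitz to a CAT(0) space, and its compact subsets have topological dimension at most $\kappa$. Every finite subset of $M$ lies in a \textit{complex}, by which we mean an isometrically embedded finite CAT(0) cube complex, with rectangular cells and the $\ell^1$ metric.\medskip

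We write $[u,v]$ for the median interval. A \textit{wall} is a partition into two non-empty convex sets, and two walls \textit{cross} if all four intersections of their sides are non-empty. At most $\kappa$ walls of $M$ can cross pairwise. A closed convex set has a \textit{gate map}, a $1$-Lipschitz retraction preserving medians. A wall that cuts the set never separates a point from its gate.

If a median cube has maximal dimension within a convex set, the interval between two adjacent corners is an arc, since a square in it would produce a larger cube. This has two consequences. First, a \textit{box}, meaning a product of $\kappa$ compact arcs, has convex image under any continuous median embedding in $M$. Second, continuous median homomorphisms $M\to\R$ separate points: to separate $u$ from $v$, take the gate map to such an arc in $[u,v]$.\medskip

We next construct random trees. A rescaled limit of pointed copies of $H$ or $\mathbb H^2$ is an $\R$-tree. In the first case a point has a \textit{height} in $[0,\infty]$, its rescaled distance from $\partial H$. In the second case we declare all heights infinite. Points of positive height have valence at least three, and the other points are leaves.

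Let $z$ be a point of positive height, represented by $u_n+iv_n$. The map
\[
(e_1,\dots,e_j)\in\{0,2\}^j\ \longmapsto\ u_n+v_n\sum_{l\le j}e_l3^{-l}+iv_n3^{-j}
\]
is a uniform quasi-isometric embedding of the rooted binary tree in $\mathbb H^2$. Truncate this tree at depth $\lfloor r_n^{5/4}\rfloor$ or, in the case of $H$, where it leaves $H$ if that happens first. Now grow a subtree from the root. At depths divisible by $\lceil r_n^{1/2}\rceil$ keep both children. At every other vertex keep one child, chosen independently at random.

Let $G(z)$ be the limit of a sequence of such subtrees, with the points of height zero removed. It contains $z$. Each of its points has at least three downward directions, and each of these continues either to height zero or forever.

\begin{lem}
Let $f$ be the rescaled limit of a sequence of uniformly regular maps $F_n$ from a product of $k$ factors, each $H$ or $\mathbb H^2$, to $\T$. Given points $z_1,\dots,z_k$ of positive height in the limit factors, the trees $G(z_i)$ can be chosen so that $f$ is uniformly bilipschitz on $G(z_1)\times\dots\times G(z_k)$. Countably many such demands can be met at once, even when trees are shared between different products.
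\end{lem}

\pf Regard each random subtree as a random embedding of one fixed model tree, and choose the $k$ embeddings independently. Let $x,y$ be vertices of the product of the model trees, at distance $\ell\ge r_n^{7/8}$ in the supremum metric. After exchanging $x$ and $y$ if necessary, some $x_i$ is at distance at least $\ell/2$ from the path joining the root to $y_i$. For large $n$, the position of $x_i$ thus involves at least $\ell/3$ random choices that do not affect $y$. Given the position of $y$, each position of $x$ has probability at most $2^{-\ell/3}$.

By (A) and regularity, at most $K^{c\ell+1}$ positions are mapped within $c\ell$ of $F_n(y)$, where $K$ is uniform. For a small uniform $c>0$, the probability that $d(F_nx,F_ny)<c\ell$ is therefore at most $K2^{-\ell/6}$. There are $\exp(O(r_n^{3/4}))$ pairs $x,y$, so with probability tending to one this happens for no pair. As $r_n^{7/8}=o(r_n)$, the limit is bilipschitz. Given countably many demands, meet the first $j(n)$ of them at stage $n$, where $j(n)\to\infty$ slowly. \fin

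Applied to a chart, Lemma 5 embeds a cube of dimension $\kappa(\Sigma_1)$ in a cone of $\T(\Sigma_2)$. The two surfaces in Theorem 1 therefore have the same complexity, which we denote by $\kappa$ from now on.

The next lemma is a local form of a result of Bowditch [Bow4, \S4], whose method goes back to Kleiner-Leeb [KL]. Our trees are not complete, so we give a proof.

\begin{lem}
Let $G_1,\dots,G_\kappa$ be $\R$-trees in which every point has valence at least three. Then, any continuous injection $f:G_1\times\dots\times G_\kappa\to M$ is a median homomorphism with convex image.
\end{lem}

\pf We first show that the images of finitely many boxes are unions of $\kappa$-cells of a single complex. By the hypothesis on valence, any box $B$ is the intersection of two boxes $B',B''$ that contain it in their interiors. Choose a box $B^+$ containing $B'$ in its interior. Triangulate $B^+$ finely, and let $\Upsilon$ be a complex containing the images of the vertices. Coning in the CAT(0) metric of $\Upsilon$ gives a map $B^+\to\Upsilon$ uniformly close to $f$. Join $f$ to this map by a CAT(0) geodesic homotopy $\Theta:B^+\times[0,1]\to M$. For a fine enough triangulation, the tracks of $\partial B^+$ miss $f(B')$.

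Suppose that $x\in B'$ and $f(x)\notin\Upsilon$. Let $S$ be the boundary sphere of $B^+\times[0,1]$. A small ball $U\subset S$ about $(x,0)$ is embedded by $\Theta$, with image disjoint from $\Theta(S-U)$. The degree one map $S\to S^\kappa$ collapsing the complement of $U$ thus factors through $\Theta(S)$. The image of $\Theta$ has dimension at most $\kappa$, so the map $\Theta(S)\to S^\kappa$ extends over it [HW, Theorem VI.4]. This makes a degree one map null-homotopic, which is absurd. Hence $f(B')\subset\Upsilon$. We may arrange the same for $B''$, and for finitely many other boxes.

Subdivide $\Upsilon$ finely. An open $\kappa$-cell meeting $f(B)$ then misses $f(\partial B')$ and $f(\partial B'')$. By invariance of domain it lies in $f(B')\cap f(B'')=f(B)$. Such cells are dense in $f(B)$ for dimension reasons, so $f(B)$ is the union of their closures.

Now let $\sigma$ be a $\kappa$-cell in $f(B)$, let $w$ be an interior point of $\sigma$, and let $v$ be a corner of $\sigma$. Among points $x\in B$ with $v\in[w,f(x)]$, choose $x_v$ to maximise $d(w,f(x))$. We claim that $x_v$ is a corner of $B$. If not, cut $B$ through $x_v$ into boxes $B_1$ and $B_2$. Take a complex for these, subdivided so that $w$ and $f(x_v)$ are vertices. By maximality, every edge of $f(B)$ at $f(x_v)$ leads towards $w$. Such edges span a cube, so $f(x_v)$ lies in only one $\kappa$-cell of $f(B)$. But it lies in a $\kappa$-cell of $f(B_1)$ and in a different one of $f(B_2)$. This proves the claim. The gate of $f(x_v)$ in $\sigma$ is $v$, so $v\mapsto x_v$ is a bijection between the corners of $\sigma$ and those of $B$.

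Let $h:M\to\R$ be a continuous median homomorphism, and let $c$ be an interior point of the interval $hf(B)$. For all but finitely many $c$, we can choose $\sigma$ and $w$ so that $h(w)=c$, with $h>c$ on one face of $\sigma$ and $h<c$ on the opposite face. Since $h(v)$ lies between $h(w)$ and $hf(x_v)$, half the corners of $B$ have $hf>c$ and half have $hf<c$. It follows that $hf|_B$ takes its maximum at half the corners and its minimum at the other half.

By continuity, the same holds for arcs and rectangles parallel to the factors. In particular, $hf$ is monotone along such arcs. Suppose it takes different values at the ends of one of them. The statement for rectangles shows that it takes the same two values at the ends of every parallel arc, and by continuity it takes them in the same order. It is then constant on a whole slice transverse to that factor. This prevents the same behaviour in any other factor, so $hf$ depends on one coordinate only and is a median homomorphism. As the functions $h$ separate points, $f$ is a median homomorphism. Images of boxes are therefore convex. \fin

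Call two pairs of points of $M$ \textit{parallel} if they are separated by the same walls, and \textit{orthogonal} if they are parallel to adjacent sides of a median square. We now translate orthogonality into the topology of the surface.

\begin{lem}
Let $(u_j,v_j)$ be finitely many pairs of distinct points of $M$. Then, there are non-empty sets of domains $\mathcal U_{j,n}$ with the following properties. If the $j$th and $k$th pairs are orthogonal, every member of $\mathcal U_{j,n}$ is distinct and disjoint from every member of $\mathcal U_{k,n}$. If $\mathcal U_{j,n}$ consists of one annulus $\gamma_n$, the rescaled limit of $\pi_{\gamma_n}$ separates $u_j$ from $v_j$.
\end{lem}

\pf Apply (D) to representatives of the given points and of the corners of squares witnessing orthogonality. We obtain one finite median algebra $\Pi$, generated by lifts of these points, and maps $q_n:\Pi\to\T$ preserving medians up to bounded error. Their limit is a homomorphism $q:\Pi\to M$. On a geodesic of $\Pi$ from the lift of $u_j$ to that of $v_j$, choose an edge $e_j$ not collapsed by $q$. Fix a large $t$, and let $\mathcal U_{j,n}$ consist of the domains in which the ends of $q_n(e_j)$ project more than $t$ apart. The distance formula shows that this set is non-empty, and also gives the last assertion.

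The wall of $\Pi$ dual to $e_j$ is the preimage of a wall of $M$ separating $u_j$ from $v_j$. For orthogonal pairs, the walls dual to $e_j$ and $e_k$ therefore cross, and so $e_j$ and $e_k$ are parallel to the sides of a square of $\Pi$. In a hyperbolic space, two long segments that are parallel up to bounded error have nearly the same ends. Thus, for $Y\in\mathcal U_{j,n}$ and $Y'\in\mathcal U_{k,n}$, the two sides parallel to $e_j$ are long in $Y$ and short in $Y'$, while the reverse holds for the other two sides. In particular $Y\ne Y'$. If $\partial Y$ cut $Y'$, then (1) would place the projections to $Y'$ of all four corners near $\partial Y$, a contradiction. Likewise $\partial Y'$ does not cut $Y$. \fin

Let $F:\T(\Sigma_1)\to\T(\Sigma_2)$ be $L$-regular. For a marking $m$ of $\Sigma_1$ and a base curve $\alpha$, let $B(m,\alpha,r)$ be the set of points $x_m(z)$ with $d(o,z_\alpha)\le r$ and all other coordinates equal to $o$. The \textit{weight} of a curve $\gamma$ of $\Sigma_2$, relative to $(m,\alpha,r)$, is the diameter of $\pi_\gamma F(B(m,\alpha,r))$. The following lemma is the heart of the proof.

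\begin{lem}
Let $r$ be large enough, depending only on $L$ and the surfaces. Then, for every $m$ and $\alpha$, there is a curve $\gamma(m,\alpha)$ whose weight exceeds that of every other curve by at least $\sqrt r$. Distinct base curves of $m$ give distinct and disjoint curves.
\end{lem}

\pf Suppose this fails for maps $F_n$, markings $m_n$ and radii $r_n\to\infty$. There are finitely many orbits of markings, so we may assume $m_n=m$, with base $P$. For each $\alpha\in P$ choose two \textit{test curves}, depending on $n$. The first has weight within one of the supremum, and the second has weight within one of the supremum over the remaining curves. For each test curve, choose two \textit{test points} of $B(m,\alpha,r_n)$ that realise its weight to within one.

Rescale by $r_n$. Let $\hH$ be the limit of $(H,o)$, and let $M$ be the cone of $\T(\Sigma_2)$ based at $F_n(x_m(o))$. For each pants decomposition $Q$ of $\Sigma_1$ fix a marking with base $Q$, using $m$ for $P$. Composing its chart with $F_n$ gives a limit map $f_Q:\hH^Q\to M$. By (C), the maps $f_Q$ and $f_{Q'}$ agree at points equal to $o$ outside $Q\cap Q'$.

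The test points define finitely many points of $\hH$. Take a non-degenerate finite subtree containing these and $o$, and let $Z$ be a countable dense subset of it consisting of points of positive height. By Lemma 5 there are trees $G_\beta(z)$, for all curves $\beta$ of $\Sigma_1$ and all $z\in Z$, such that every $f_Q$ is uniformly bilipschitz on every product $\prod_{\beta\in Q}G_\beta(z_\beta)$. Lemma 6 applies to all these products. A \textit{$\beta$-segment} will mean the pair of ends of $f_Q(\sigma\times\{y\})$, where $\sigma$ is an arc in some $G_\beta(z)$, where $\beta\in Q$, and where $y\in Z^{Q-\beta}$.\smallskip

\textit{Step 1: all $\beta$-segments with the same arc are parallel.} Enlarge $\sigma=[a,b]$ to a compact tree $T\subset G_\beta(z)$ by adding two legs at each end. Each map $g=f_Q(\cdot,y)$ is a uniformly bilipschitz median embedding of $T$ with convex image. Let $g'$ be another such map, and let $\rho$ be the gate map to $g(T)$. In a tree, a small movement of the tips of a tripod does not move its centre. So if $g'$ is close enough to $g$, in terms of $T$ only, then $\rho g'(a)=g(a)$ and $\rho g'(b)=g(b)$. Every wall separating $g(a)$ from $g(b)$ then separates $g'(a)$ from $g'(b)$, and the converse holds by symmetry.

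Any two points of $Z^{Q-\beta}$ are joined by chains with arbitrarily small steps. Moreover, $f_Q(\cdot,y)$ is close to $f_{Q'}(\cdot,y')$ when all coordinates of $y$ and $y'$ are close to $o$. This completes the step.

If $\beta$ and $\beta'$ are distinct and disjoint, an arc for $\beta$ and an arc for $\beta'$ span a rectangle in one of our products. Hence every $\beta$-segment is orthogonal to every $\beta'$-segment.\smallskip

\textit{Step 2: pentagons.} For each $\beta\in P$ choose an adjacent curve $\beta'\in P$, and a pentagon through the edge $\beta\beta'$ in the link of $P-\{\beta,\beta'\}$. Let $\beta^*$ be the other neighbour of $\beta'$ in this pentagon. Let $X\supset P$ be the finite set of all vertices of these pentagons.

Fix $\eta>0$, very small compared with every non-zero rescaled limit of the weight of a test curve. We choose a finite family of segments. For each $\beta\in X$, take a $\beta$-segment whose arc lies in the open unit ball about $o$. Also, for each $\alpha\in P$, each test point of $\alpha$, and each $\beta\in X$ not crossing $\alpha$, take a $\beta$-segment lying within $\eta$ of the image of that test point. To find one, choose $Q\supset\{\alpha,\beta\}$, approximate the test point by a point of $Z^Q$, and use a short arc at the root.

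Apply Lemma 7 to this family. For $\beta\in X$, let $U(\beta)$ be the set of curves in the domains attached to the chosen $\beta$-segments, an annulus contributing its core. Any selection of one curve from each $U(\beta)$ takes distinct disjoint curves to distinct disjoint curves. It thus takes each of our pentagons to a closed path of length five in the link of a multicurve with $\kappa-2$ curves. This link is not bipartite, so it is a copy of $\mathcal G$. As $\mathcal G$ has no triangles, the path is embedded. As $\mathcal G$ has no cycles of length four, each vertex of the path is determined by its two neighbours.

The selections were independent, so each $U(\beta)$ consists of one curve $\gamma(\beta)$. The domains attached to $\beta$-segments are thus all equal to this annulus. Furthermore $\gamma(P)$ is a pants decomposition, and $\gamma(\beta^*)$ crosses $\gamma(\beta)$ for every $\beta\in P$.\smallskip

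\textit{Step 3: weights.} Fix $\alpha\in P$. The limit $p$ of $\pi_{\gamma(\alpha)}$ is a Lipschitz median homomorphism from $M$ to an $\R$-tree. By Lemma 7, it separates the ends of an $\alpha$-segment whose arc $\sigma$ lies in the open unit ball. By Step 1, it separates the ends of $f_P(\sigma\times\{y\})$ by the same amount for all $y\in Z^{P-\alpha}$. Letting $y$ tend to $(o,\dots,o)$, we see that the rescaled weight of $\gamma(\alpha)$ has a positive limit.

Let $\delta\ne\gamma(\alpha)$ be a test curve of $\alpha$. Either $\delta$ crosses a curve of $\gamma(P)$, or it equals $\gamma(\beta)$ for some $\beta\in P-\alpha$ and crosses $\gamma(\beta^*)$. In both cases it crosses $\gamma(\beta_0)$ for some $\beta_0\in X$ not crossing $\alpha$. Apply (1), with $Y=\gamma(\beta_0)$ and $Y'=\delta$, to the $\beta_0$-segments chosen near the two test points of $\delta$. The images of both test points project within $O(\eta r_n)$ of $\pi_\delta(\gamma(\beta_0))$, where the implied constant depends only on the surfaces. By the choice of $\eta$, the weight of $\delta$ is $o(r_n)$.

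So the first test curve is $\gamma(\alpha)$, and all other curves have weight $o(r_n)$, uniformly. The lemma therefore holds for $F_n$, $m$ and $r_n$, contrary to assumption. \fin

\begin{lem}
After composing $F$ with the isometry induced by a homeomorphism, we have $\Sigma_1=\Sigma_2$, and $F$ moves each point of the thick part by at most a constant $C_0$ depending only on $L$ and the surface.
\end{lem}

\pf Fix a large $r$. Suppose that $m$ and $m'$ differ by an elementary move and both have $\alpha$ as a base curve. By (C), the sets $B(m,\alpha,r)$ and $B(m',\alpha,r)$ are at Hausdorff distance bounded independently of $r$. The gap $\sqrt r$ in Lemma 8 then forces $\gamma(m,\alpha)=\gamma(m',\alpha)$. Markings with base curve $\alpha$ are connected by such moves, so this curve depends only on $\alpha$. We obtain a simplicial map of curve complexes that collapses no edge. By Lemma 4 it is induced by a homeomorphism, and we may assume it is the identity.

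Now (1) bounds $d_Y(F(x_m(o)),\alpha)$ for every base curve $\alpha$ of $m$ and every domain $Y$ cut by $\alpha$. The same holds for the transversals, since they are base curves of neighbouring markings. Every domain is cut by some curve of $m$. Hence $F(x_m(o))$ and $x_m(o)$ have uniformly close projections, and the distance formula applies. \fin

It remains to treat the thin part. Let $e(x)$ be the distance from $x$ to the thick part. Let $D(x)$ be the supremum of $d(x,Fx)$ over all $L$-regular maps that move the thick part by at most $C_0$. This is bounded by a linear function of $e(x)$, and we must show that it is bounded. By Lemma 6 and continuity, the limit of any sequence of charts, or of extended charts, is a closed convex subset of the cone and carries the product median.

We first show that $D(x)=o(e(x))$ as $e(x)\to\infty$. Take any such maps $F_n$ and any points $x_n$ with $e(x_n)\to\infty$. Form the cone $M$ at $x_n$ with scales $e(x_n)$, and let $f:M\to M$ be the limit map. The base point lies in a limit $E$ of charts in which all heights are finite. The map $f$ fixes every point of $E$ whose heights are all zero. Let $z\in E$ have positive heights. By Lemmas 5 and 6, $f$ preserves medians on the closure of some product $\prod G(z_\alpha)$. Since $z$ is the median of three points of this closure whose heights are all zero, $f(z)=z$. By continuity $f$ fixes the base point, as required.

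Suppose now that $D$ is unbounded. The function $D-e/n$ is bounded above, and we choose $x_n$ within one of its supremum. Then $D(x_n)\to\infty$, and
\[
D(y)\le D(x_n)+1+d(x_n,y)/n\quad\text{for all }y.
\]
Choose $F_n$ with $d(x_n,F_nx_n)\ge D(x_n)-1$, and form the cone $M$ at $x_n$ with scales $D(x_n)$. The limit map $f$ has bounded displacement and moves the base point.

Let $E=\prod E_\alpha$ be a limit of charts containing the base point, and let $z\in E$ have positive heights. Fix $\alpha$, and let $E'\supset E$ be the limit of the extended charts, in which $E_\alpha$ is replaced by a limit $V$ of hyperbolic planes. Apply Lemmas 5 and 6 to $E'$ at $z$. For $u\in G(z_\alpha)\subset V$, replace $z_\alpha$ by $u$, apply $f$, and take the $V$-coordinate of the gate in $E'$. This defines a median homomorphism $G(z_\alpha)\to V$ of bounded displacement. As $z_\alpha$ is the centre of an infinite tripod in $G(z_\alpha)$, it is fixed. This holds for every $\alpha$, so the gate of $f(z)$ in $E$ is $z$.

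By continuity, $f$ moves some $z\in E$ of positive heights. Choose a continuous median homomorphism $M\to\R$ separating $z$ from $f(z)$. It gives a wall separating $B$ from $f(B)$, for a small box $B\subset E$ about $z$. Now take one wall in each factor of $E$ cutting the corresponding side of $B$, and pull these back by the gate map. These $\kappa$ walls cross pairwise. Each cuts both $B$ and $f(B)$, and so crosses the first wall. We have found $\kappa+1$ pairwise crossing walls, a contradiction. Theorem 1 is proved.

\section*{\S2. Proper holomorphic maps.}

We recall two classical facts (see [Ro], [Hu]). The Teichm\"uller metric is the Kobayashi metric, so holomorphic maps between Teichm\"uller spaces are $1$-Lipschitz. Also, for each $x\in\T$, the suitably scaled Bers embedding $b$ identifies $\T$ with a domain in a normed space, with $b(x)=0$. This domain contains the open unit ball and lies in the ball of radius three.

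Let $F:\T\to N$ be a proper holomorphic map to a connected complex manifold of no greater dimension. Its fibres are compact analytic subsets of a bounded domain, and so are finite. Thus the dimensions agree, and $F$ is a branched covering of some finite degree $k$. We count fibres with multiplicity. Any symmetric polynomial in the values of a holomorphic function on the fibres is then holomorphic on $N$.

\begin{lem}
There is a constant $C$, depending only on $k$, with the following property. Let $J:\T'\to N$ be a holomorphic map from a Teichm\"uller space, and suppose $F(x)=J(y)$. Then, for each $y'\in\T'$, there is $x'$ with $F(x')=J(y')$ and $d(x,x')\le C\,d(y,y')+C$.
\end{lem}

\pf Let $b$ be the Bers embedding at $x$, and let $x_1,\dots,x_k$ be the fibre over $J(y')$. Suppose that $\|b(x_i)\|\ge1/2$ for all $i$. Choose linear functionals $\lambda_i$ of norm one with $\lambda_i(b(x_i))=\|b(x_i)\|$, and put
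\[
u=\prod_{i=1}^k\Bigl(1-\frac{\lambda_i\circ b}{\|b(x_i)\|}\Bigr),\qquad w(q)=\prod_{F(p)=J(q)}\bigl(1-u(p)\bigr).
\]
Then $|u|\le7^k$, while $u(x)=1$ and $u(x_i)=0$. So $w$ is holomorphic on $\T'$ and bounded by $(1+7^k)^k$, with $w(y)=0$ and $w(y')=1$. The Schwarz lemma gives $d(y,y')\ge c$, for some $c>0$ depending only on $k$.

Thus, if $d(y,y')<c$, some $x_i$ has $\|b(x_i)\|<1/2$, and so lies within distance one of $x$. The general case follows by subdividing a geodesic from $y$ to $y'$. \fin

We can now prove Theorem 2. The map $F:\T(\Sigma_1)\to\T(\Sigma_2)$ is $1$-Lipschitz. By Lemma 10, with $J$ the identity, the preimage of a unit ball lies within $2C$ of the fibre over its centre. So $F$ is regular, by (A), and Theorem 1 places it at bounded distance from a surjective isometry. Teichm\"uller geodesics are unique and vary continuously with their ends, so they give a proper homotopy from $F$ to this isometry. Hence $k=1$, and $F$ is a biholomorphism.\medskip

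We turn to Theorem 3, and assume $k\ge2$. As $\Sigma$ is not exceptional, the automorphism group $\Gamma$ of $\T$ is the group of orientation preserving mapping classes [Ro], [EK]. Fix $x_0\in\T$ with trivial stabiliser, and $\theta>0$ such that every non-trivial element moves $x_0$ by more than $2\theta$. Fix also a Cayley graph of $\Gamma$, and $R_0$ such that each generator moves $x_0$ by less than $R_0$.

Write $[x]$ for the fibre of $F$ through $x$. Let $s(x)$ be the least distance between two of its $k$ points, so that $s(x)=0$ if it has a multiple point. We shall find orbit points where $s$ is large, show that fibres near them are approximately given by mapping classes, and then propagate this description.

\begin{lem}
Let $u_1,\dots,u_l$ be bounded holomorphic functions on $\T$. Then, there are $g_n\in\Gamma$ such that each $u_i\circ g_n$ converges locally uniformly to a constant $c_i$, with $\sum|c_i|^2=\sup\sum|u_i|^2$.
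\end{lem}

\pf The function $\sup_g\sum|u_i\circ g|^2$ is bounded, continuous, plurisubharmonic and $\Gamma$-invariant. Moduli space has a smooth quasi-projective finite cover, on which bounded plurisubharmonic functions are constant. So this function is constant. Choose $g_n$ realising its value at $x_0$ in the limit, and apply Montel's theorem. The sum of the squared moduli of the limit functions attains its maximum at $x_0$, so they are all constant. \fin

\begin{lem}
The function $s$ is unbounded on $\Gamma x_0$.
\end{lem}

\pf Choose a bounded holomorphic function $u$ taking $k$ distinct values on some fibre. Let $\sigma_1(x),\dots,\sigma_k(x)$ be the elementary symmetric functions of its values on $[x]$, and let $\Delta(x)$ be their discriminant. Apply Lemma 11 to $\Delta,\eta\sigma_1,\dots,\eta\sigma_k$, with $\eta>0$ so small that the limit of $\Delta\circ g_n$ must be non-zero. Put $x_n=g_nx_0$. For $y$ at bounded distance from $x_n$, the values of $u$ on $[y]$ converge uniformly to $k$ distinct numbers.

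Suppose that two points of $[x_n]$ stay at bounded distance along a subsequence. By Lemma 10, with $J=F$, each point of the geodesic between them lies in $[y]$ for some $y$ at bounded distance from $x_n$. By connectedness, $u$ stays near just one of the $k$ numbers along this geodesic. Then $\Delta(x_n)\to0$, a contradiction. \fin

The next lemma is a rescaling argument of a kind familiar in several complex variables.

\begin{lem}
For each $\eta>0$ there is $R$, depending only on $\eta$ and $k$, with the following property. If $x\in\Gamma x_0$ and $s(x)\ge R$, then there are $g_1,\dots,g_k\in\Gamma$ such that, whenever $d(x,y)\le R_0$, the points of $[y]$ can be numbered $y_1,\dots,y_k$ with $d(y_i,g_iy)\le\eta$.
\end{lem}

\pf We may take $x=x_0$, and consider a sequence of proper maps of degree $k$ for which $s(x_0)\to\infty$. Let $p_n$ be a point of the fibre through $x_0$. By Lemma 10, for $y$ in a ball about $x_0$ whose radius tends slowly to infinity, $[y]$ has exactly one point in each of $k$ disjoint balls about the points of $[x_0]$. The one near $p_n$ defines a holomorphic map $\phi_n$, with $\phi_n(x_0)=p_n$. In the same way we obtain an inverse $\psi_n$ on balls about $p_n$ with radii tending to infinity. The Schwarz lemma, applied in Bers embeddings, shows that these maps are equicontinuous on balls of fixed radius.

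Suppose that the shortest curve at $p_n$ has length tending to zero. The Dehn twist $\tau_n$ about it moves $p_n$ by a distance tending to zero, while its powers move $p_n$ arbitrarily far. Let $j_n$ be the least positive integer for which $\psi_n\tau_n^{j_n}\phi_n$ moves $x_0$ by at least $\theta$. This displacement tends to $\theta$, and $d(p_n,\tau_n^{j_n}p_n)$ is bounded. Along a subsequence, the maps $\psi_n\tau_n^{\pm j_n}\phi_n$ thus converge to mutually inverse holomorphic self-maps of $\T$. We obtain an element of $\Gamma$ moving $x_0$ by exactly $\theta$, which is impossible.

So the $p_n$ stay in a compact part of moduli space. After composing with elements of $\Gamma$ and passing to a subsequence, $\phi_n$ converges to an automorphism of $\T$, that is, to an element of $\Gamma$. Doing this for each of the $k$ points of the fibre proves the lemma. \fin

To propagate, we use three facts about $\C(\Sigma)$. It is hyperbolic [MM1]. Any two elements of $\Gamma$ are joined by a path in the Cayley graph whose image in $\C(\Sigma)$ stays uniformly close to a geodesic [MM2]. Finally, the action is acylindrical [Bow1]: given $K$, only finitely many elements move each of two sufficiently distant curves by at most $K$. Fix a curve $a$, and write $|g|$ for the distance from $a$ to $ga$.

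\begin{lem}
Let $\Lambda_n\subset\Gamma$ be sets of bounded size, closed under inversion, such that $\min_{\lambda\in\Lambda_n}d(x_0,\lambda x_0)\to\infty$, and let $R>0$. Then, for infinitely many $n$, there is a connected subset $\Omega$ of the Cayley graph, containing the identity, with the following properties. Two left translates of $\Omega$ cover $\Gamma$. For $g\in\Omega$ and $\lambda\in\Lambda_n$, the distance $d(gx_0,\lambda gx_0)$ is at least $R$, and it tends to infinity with $|g|$.
\end{lem}

\pf Write $(\cdot\mid\cdot)$ for the Gromov product at $a$. Take more distinct attracting points of pseudo-Anosov elements than any $\Lambda_n$ has members. A curve has large Gromov product with at most one of them. After passing to a subsequence, one such point $\xi$ therefore has $(\lambda a\mid\xi)$ uniformly bounded for $\lambda\in\Lambda_n$. Let $U_t$ be the set of curves $b$ with $(b\mid\xi)\ge t$.

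We claim that $(b\mid\lambda b)$ is uniformly bounded for $b\in U_t$ and $\lambda\in\Lambda_n$, once $t$ and $n$ are large. Otherwise there are $b_j\to\xi$ and $\lambda_j\in\Lambda_{n_j}$, with $n_j\to\infty$, such that $\lambda_jb_j\to\xi$. Then
\[
|\lambda_j|=(\lambda_ja\mid\lambda_jb_j)+(\lambda_j^{-1}a\mid b_j)
\]
is bounded. Any fixed curve on a quasi-axis leading to $\xi$ eventually lies uniformly close to both $[a,b_j]$ and $[\lambda_ja,\lambda_jb_j]$. It is thus moved a uniformly bounded distance by $\lambda_j$. Acylindricity allows only finitely many such $\lambda_j$, a contradiction.

So $\lambda$ moves each $b\in U_t$ by at least its distance from $a$, less a constant. Since $\pi_\Sigma$ is coarsely Lipschitz, the required estimates hold on $\{g:ga\in U_t\}$, after increasing $t$. For a larger $t'$, the set $\{g:ga\in U_{t'}\}$ lies in one component of this set. Let $\Omega$ be that component together with a path joining it to the identity. The path is finite and independent of $n$, so the lower bound $R$ holds on it for large $n$.

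Finally, a large negative power of our pseudo-Anosov element carries the complement of $U_{t'}$ into a small neighbourhood of its repelling point. Such a neighbourhood is disjoint from one of its translates. So two translates of $U_{t'}$ contain all curves, and two translates of $\Omega$ cover $\Gamma$. \fin

We now finish the proof of Theorem 3. Let $R$ be given by Lemma 13 for $\eta=\theta$. By Lemma 12, precomposing $F$ with elements of $\Gamma$ makes $s(x_0)$ as large as we wish. For each such precomposition, Lemma 13 provides $g_1,\dots,g_k$ at $x_0$. Apply Lemma 14 to the sets $\{g_i^{-1}g_j:i\ne j\}$, with the constant $R+2\theta$. We fix one resulting map $F$, its elements $g_i$, and the set $\Omega$.

We claim that, for every $x\in\Omega x_0$, the fibre $[x]$ lies within $\theta$ of $g_1x,\dots,g_kx$, point by point. This holds at $x_0$. If it holds at $x$, then $s(x)\ge R$, and Lemma 13 provides elements $g_i'$ at $x$. After renumbering, $d(g_ix,g_i'x)\le2\theta$, and so $g_i'=g_i$. The claim thus passes to the neighbours of $x$, and follows by connectedness. Moreover, $s(gx_0)\to\infty$ as $|g|\to\infty$ in $\Omega$. By Lemma 13 again, the error in the claim then tends to zero.

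Fix $i$ and a bounded holomorphic function $u$, and put
\[
w(x)=\prod_{p\in[x]}\bigl(u(p)-u(g_ix)\bigr).
\]
This is bounded and holomorphic. As $u$ is Lipschitz, $w(gx_0)\to0$ when $|g|\to\infty$ in $\Omega$. Write $\Gamma=h_1\Omega\cup h_2\Omega$, and let $W=(w\circ h_1^{-1})(w\circ h_2^{-1})$. Then $W(gx_0)\to0$ when $|g|\to\infty$ in $\Gamma$. By Lemma 11, some sequence $W\circ\gamma_n$, with $\gamma_n\in\Gamma$, converges to a constant of modulus $\sup|W|$. For any $g$, one of $|\gamma_n|$ and $|\gamma_ng|$ is at least $|g|/2$, so this constant is zero. Hence $W$, and therefore $w$, vanishes identically.

Bounded holomorphic functions separate the points of any finite set, so $g_ix\in[x]$ for all $x$. The group $G$ of automorphisms preserving $F$ therefore has at least $k$ elements. It acts freely on a generic fibre, so it has exactly $k$. The induced map $\T/G\to N$ has degree one, and the fibres of $F$ are the orbits of $G$.

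The critical set of $F$ is now the set of points with non-trivial stabiliser in $G$. Being the zero set of a Jacobian, it is empty or a hypersurface. In genus at least four, the Riemann surfaces with a non-trivial automorphism form a locus of codimension at least two. The critical set is then empty, and the finite group $G$ acts freely on a contractible manifold. Thus $G$ is trivial, and Theorem 3 follows.

\section*{References.}
\setlength{\parindent}{0em}\setlength{\parskip}{0.4em}

[A] H. Alexander, \textit{Proper holomorphic mappings in $\mathbb C^n$} : Indiana University Mathematics Journal \textbf{26} (1977) 137--146.

[BHS] J. Behrstock, M. F. Hagen, A. Sisto, \textit{Hierarchically hyperbolic spaces I: Curve complexes for cubical groups} : Geometry \& Topology \textbf{21} (2017) 1731--1804.

[BST] I. Benjamini, O. Schramm, \'A. Tim\'ar, \textit{On the separation profile of infinite graphs} : Groups, Geometry, and Dynamics \textbf{6} (2012) 639--658.

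[Ben] O. Bensaid, \textit{Coarse embeddings of symmetric spaces and Euclidean buildings} : arXiv:2201.06442.

[Bow1] B. H. Bowditch, \textit{Tight geodesics in the curve complex} : Inventiones Mathematicae \textbf{171} (2008) 281--300.

[Bow2] B. H. Bowditch, \textit{Some properties of median metric spaces} : Groups, Geometry, and Dynamics \textbf{10} (2016) 279--317.

[Bow3] B. H. Bowditch, \textit{Large-scale rank and rigidity of the Teichm\"uller metric} : Journal of Topology \textbf{9} (2016) 985--1020.

[Bow4] B. H. Bowditch, \textit{Large-scale rigidity properties of the mapping class groups} : Pacific Journal of Mathematics \textbf{293} (2018) 1--73.

[D] M. G. Durham, \textit{The augmented marking complex of a surface} : Journal of the London Mathematical Society \textbf{94} (2016) 933--969.

[EK] C. J. Earle, I. Kra, \textit{On isometries between Teichm\"uller spaces} : Duke Mathematical Journal \textbf{41} (1974) 583--591.

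[EMR] A. Eskin, H. Masur, K. Rafi, \textit{Rigidity of Teichm\"uller space} : Geometry \& Topology \textbf{22} (2018) 4259--4306.

[G] A. Gurieva, \textit{Self measurable embeddings of mapping class groups} : arXiv:2610.12054.

[HS] M. Hagen, A. Sisto, \textit{Coarse embeddings of products of trees as quasi-isometry invariants} : arXiv:2607.08356.

[He1] J. Hern\'andez Hern\'andez, \textit{Edge-preserving maps of curve graphs} : arXiv:1611.08328.

[He2] J. Hern\'andez Hern\'andez, \textit{Graph morphisms and exhaustion of curve graphs of low-genus surfaces} : arXiv:2307.15161.

[Hu] J. H. Hubbard, \textit{Teichm\"uller theory and applications to geometry, topology, and dynamics, Volume 1} : Matrix Editions (2006).

[HW] W. Hurewicz, H. Wallman, \textit{Dimension theory} : Princeton University Press (1941).

[Irm] E. Irmak, \textit{Edge preserving maps of the curve graphs in low genus} : Topology Proceedings \textbf{54} (2019), arXiv:1803.08806.

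[Iva] N. V. Ivanov, \textit{Automorphisms of complexes of curves and of Teichm\"uller spaces} : International Mathematics Research Notices \textbf{14} (1997) 651--666.

[KL] B. Kleiner, B. Leeb, \textit{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings} : Publications Math\'ematiques de l'IH\'ES \textbf{86} (1997) 115--197.

[K] M. Korkmaz, \textit{Automorphisms of complexes of curves on punctured spheres and on punctured tori} : Topology and its Applications \textbf{95} (1999) 85--111.

[L] F. Luo, \textit{Automorphisms of the complex of curves} : Topology \textbf{39} (2000) 283--298.

[MM1] H. A. Masur, Y. N. Minsky, \textit{Geometry of the complex of curves I: Hyperbolicity} : Inventiones Mathematicae \textbf{138} (1999) 103--149.

[MM2] H. A. Masur, Y. N. Minsky, \textit{Geometry of the complex of curves II: Hierarchical structure} : Geometric and Functional Analysis \textbf{10} (2000) 902--974.

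[McM] C. T. McMullen, \textit{The moduli space of Riemann surfaces is K\"ahler hyperbolic} : Annals of Mathematics \textbf{151} (2000) 327--357.

[Min] Y. N. Minsky, \textit{Extremal length estimates and product regions in Teichm\"uller space} : Duke Mathematical Journal \textbf{83} (1996) 249--286.

[Ra] K. Rafi, \textit{A combinatorial model for the Teichm\"uller metric} : Geometric and Functional Analysis \textbf{17} (2007) 936--959.

[RS] K. Rafi, S. Schleimer, \textit{Curve complexes are rigid} : Duke Mathematical Journal \textbf{158} (2011) 225--246.

[Ro] H. L. Royden, \textit{Automorphisms and isometries of Teichm\"uller space} : in ``Advances in the theory of Riemann surfaces'', Annals of Mathematics Studies \textbf{66} (1971) 369--383.

[Ru] W. Rudin, \textit{Proper holomorphic maps and finite reflection groups} : Indiana University Mathematics Journal \textbf{31} (1982) 701--720.

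[Sha] K. J. Shackleton, \textit{Combinatorial rigidity in curve complexes and mapping class groups} : Pacific Journal of Mathematics \textbf{230} (2007) 217--232.

\end{document}
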